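\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{atheorem}{Theorem}[section]
\newtheorem{acor}[atheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\hgt}{\mathrm{ht}}
\renewcommand{\hat}{\widehat}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

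\begin{document}

\title[Local systems with prescribed monodromy group]{$\ell$-adic local systems with prescribed monodromy group: the unramified and tame cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a non-trivial connected semisimple group over $\Ql$. We prove that every smooth projective curve of sufficiently large genus, over any finite field $\Fq$ with $\ell\nmid q$, carries an everywhere unramified local system whose geometric and arithmetic monodromy groups are both $H$. The bound on the genus depends only on $H$, and neither the curve nor the constant field is extended. More generally, a curve of genus $g$ with $s$ punctures carries at least $q^{c(2g+s)}$ such local systems with unipotent local monodromies as soon as $2g+s$ is large, where $c>0$ depends only on $H$. We deduce the existence of everywhere unramified cusp forms with full Sato--Tate group, and of geometrically connected étale Galois covers with groups of every Lie type.
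\end{abstract}
\maketitle

\section{Introduction}

The fundamental group of a compact Riemann surface of genus at least $2$ has a free quotient of rank $2$. Consequently every connected semisimple complex group is the monodromy group of a local system on that surface. For a curve over a finite field the situation is much more rigid, because a representation of the geometric fundamental group has to be compatible with Frobenius. Up to twist, there are only finitely many irreducible $\ell$-adic local systems of given rank and bounded ramification (see \cite{EK}). By a theorem of Grothendieck \cite[1.3.9]{Weil2}, their geometric monodromy groups have semisimple identity component.

This article is about the inverse problem: \emph{which connected semisimple groups occur on a given curve, over its given field of constants, without auxiliary ramification?} It is a function field form of Serre's question on motives with prescribed Galois group \cite{Serre}, in which the base and the places of bad reduction are prescribed too.

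Most known realizations come from rigid local systems on open subsets of $\mathbb{P}^1$. Katz \cite{Katz1} obtains classical groups and $G_2$ from Kloosterman sheaves. Heinloth, Ngô and Yun \cite{HNY} obtain, among others, $F_4$, $E_7$ and $E_8$. These sheaves are wildly ramified. Tame examples with exceptional monodromy, on $\mathbb{P}^1$ minus three points, are due to Dettweiler and Reiter \cite{DR} and to Yun \cite{Yun}.

For an arbitrary group, the closest earlier work is that of Böckle, Harris, Khare and Thorne \cite{BHKT}. Their deformation theory produces Zariski dense representations by lifting representations modulo $\ell$ with large image. Such a residual representation has to be supplied first, and in general this is done by choosing the curve or by enlarging its function field. On a fixed projective curve, the formulas of Drinfeld \cite{Drinfeld} and Yu \cite{Yu} count the geometrically irreducible local systems of rank $n$, but do not determine their monodromy groups. To our knowledge it was not known, for instance, whether all curves of large genus over $\mathbb{F}_2$ carry an unramified local system with monodromy group $E_8$.

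\subsection{Local systems with a given monodromy group}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\Fq$. Let $S$ be a finite, possibly empty, set of closed points, of total degree $s$. Put
\[U=X-S,\qquad \overline{U}=U\otimes\overline{\mathbb{F}}_q,\qquad b=2g+s.\]
The Euler characteristic of $\overline U$ is $2-b$. Let $\ell$ be a prime not dividing $q$.

\begin{atheorem}\label{MAIN}
Let $H$ be a non-trivial connected semisimple group over $\Ql$. There are constants $b_0$ and $c>0$, depending only on the root system of $H$, with the following property. If $b\geq b_0$, there are at least $q^{cb}$ pairwise non-conjugate continuous homomorphisms
\[\sigma:\pi_1(U)\longrightarrow H(\Ql)\]
such that $\sigma(\pi_1(\overline U))$ is Zariski dense in $H$ and the inertia groups at $S$ are sent to unipotent elements.
\end{atheorem}

There is no condition on $q$ or on the characteristic. For $S=\emptyset$ the local systems are everywhere unramified. For $X=\mathbb{P}^1$ the theorem gives tame realizations of every connected semisimple group over $\mathbb{F}_p(t)$, unramified outside any one place of large degree.

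The theorem says nothing about the curves with $b<b_0$, and we do not determine the best value of $b_0$. Some lower bound depending on $H$ is necessary: by the finiteness recalled above, a fixed curve carries no tame local system with geometric and arithmetic monodromy group $SL_2^m$ when $m$ is large. We do not know whether one value of $b_0$ works for all simple groups.

\subsection{Cusp forms and finite covers}
The local systems that we find are Langlands parameters of cusp forms. This gives the following statement.

\begin{atheorem}\label{CUSP}
Let $G$ be a non-trivial split adjoint semisimple group, and let $b_0,c$ be the constants attached to its dual group $H$. If $2g\geq b_0$, then $G$ has at least $q^{2cg}$ everywhere unramified cuspidal automorphic representations over $\Fq(X)$ which are tempered at every place and have a Langlands parameter with geometric monodromy group $H$.
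\end{atheorem}

By Deligne's equidistribution theorem, the Sato--Tate group of each of these representations is a maximal compact subgroup of $H(\mathbb{C})$. Reducing modulo primes, we also obtain unramified solutions of the regular inverse Galois problem.

\begin{acor}\label{COVER}
Let $H$ be a non-trivial split simply connected semisimple group over $\mathbb{Z}$, and suppose that $2g\geq b_0$. For a set of primes $\ell'$ of positive density, $X$ has a geometrically connected étale Galois cover over $\Fq$ with group $H(\mathbb{F}_{\ell'})$.
\end{acor}

\subsection{Outline of the proof}
Let $G$ be the group dual to $H$. A $G$-bundle on $X$ with flags at $S$ defines a spectral measure for the Hecke operators. Almost every point of the spectrum comes from a tame $H$-local system, by the work of V.~Lafforgue and of Genestier and V.~Lafforgue. The moments of the measure are sums over the meromorphic automorphisms of the bundle. For test functions of small support only the identity contributes, and the moments are those of the Plancherel measure. This relation between injectivity radius and Plancherel measure is classical; see \cite{McKay} for graphs and \cite{7s} for locally symmetric spaces.

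If the monodromy group is smaller than $H$, it has invariants in a fixed representation $V$ with $V^H=0$, as in Larsen's alternative \cite{Katz2}. Deligne's theorem then makes a sum of Frobenius traces on $V$ large, whereas the Plancherel moments make it small with high probability. The same test rules out Eisenstein series and non-tempered cusp forms, so we need neither a truncation nor the Ramanujan conjecture. Averages of Hecke eigenvalues have been combined with Lafforgue's parameters, for another purpose, by Sawin and Templier \cite{ST}.

The error term in Deligne's theorem grows with $b$. We therefore need an injectivity radius that grows with $b$ too, and we cannot increase the level to get it. In Section \ref{S4} we construct bundles with no non-trivial meromorphic automorphism of polar degree at most $\varepsilon b$. Section \ref{S2} contains the criterion for Zariski density, and Section \ref{S3} the study of the spectral measure. The proofs are concluded in Section \ref{S5}.

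\section{Hecke eigenvalues and $\ell$-adic local systems}\label{S2}

In this section we attach a local system to any Hecke eigenfunction. We then give inequalities on the eigenvalues which force its monodromy group to be $H$.

\subsection{Notation}\label{notation}
Let $F=\Fq(X)$, with ring of adèles $\AAA$. For a closed point $x$, let $F_x$, $\ooo_x$ and $\varpi_x$ be the completion, its ring of integers and a uniformizer, and put $q_x=q^{\deg x}$. Let $|U|$ be the set of closed points of $U$, and $U_n$ the subset of points of degree $n$. We assume $b\geq1$. We identify $\Ql$ with $\mathbb{C}$, and weights refer to this identification.

Until Section \ref{S5}, the group $H$ is simply connected. Let $G$ be the split adjoint group over $\Fq$ with dual group $H$. Let $T\subseteq B=TN$ be a split maximal torus and a Borel subgroup. Write $\mathfrak{g}$ and $\mathfrak t$ for the Lie algebras of $G$ and $T$, and put $e=\dim G$.

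Let $K_x=G(\ooo_x)$ for $x\notin S$, and let $K_x$ be the Iwahori subgroup attached to $B$ for $x\in S$. Each $K_x$ has volume $1$. Put
\[K=\prod_xK_x,\qquad Y=G(F)\backslash G(\AAA)/K.\]
Let $\HH=\bigotimes_{x\in|U|}\HH_x$ be the tensor product of the spherical Hecke algebras. We view its elements as $K$-bi-invariant functions on $G(\AAA)$, with factor the characteristic function of $K_x$ at each $x\in S$. It acts on all functions on $Y$ by
\[(T_f\varphi)(z)=\int_{G(\AAA)} f(h)\varphi(zh)\,dh.\]
Let $\CC$ be the space of families $a=(a_x)_{x\in|U|}$ of semisimple conjugacy classes of $H(\mathbb{C})$. The Satake isomorphism $f\mapsto\hat f$ identifies $\CC$ with the set of characters of $\HH$.

\subsection{The parameter of a Hecke eigenfunction}
Let $M$ be a standard Levi subgroup of $G$, with centre $Z_M$ and dual group $\hat M\subseteq H$. Let $\Xi$ be a cocompact lattice in $Z_M(F)\backslash Z_M(\AAA)$. We use the following two results.
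\begin{enumerate}
\item[(L1)] The space of cuspidal functions on $M(F)\backslash M(\AAA)/\Xi$ of principal level $S$ is finite dimensional \cite{Harder}. It is a direct sum of modules $\mathfrak H_\tau$ for the Hecke algebra of that level, indexed by conjugacy classes of continuous semisimple homomorphisms $\tau:\pi_1(U)\to\hat M(\Ql)$. At $x\in|U|$, the spherical Hecke algebra acts on $\mathfrak H_\tau$ through the semisimple part of $\tau(\Frob_x)$ \cite[Théorème 0.1]{VL}.
\item[(L2)] If a cuspidal representation $\pi$ occurs in $\mathfrak H_\tau$, the semisimplified restriction of $\tau$ to a decomposition group at $x$ depends only on $\pi_x$. The resulting local parametrization is compatible with parabolic induction and with class field theory for split tori \cite[Théorème 0.1]{GL}.
\end{enumerate}
Let $W(U)\subseteq\pi_1(U)$ be the Weil group.

\begin{prop}\label{param}
Let $a\in\CC$. Suppose that there is a non-zero function $\varphi$ on $Y$ such that $T_f\varphi=\hat f(a)\varphi$ for all $f\in\HH$. Then there is a continuous homomorphism $\sigma:W(U)\to H(\Ql)$ with the following properties.
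\begin{enumerate}
\item For $x\in |U|$, the semisimple part of $\sigma(\Frob_x)$ lies in $a_x$.
\item The inertia groups at $S$ are sent to unipotent elements. In particular $\sigma$ is tame.
\item The Zariski closure $H_\sigma$ of $\sigma(\pi_1(\overline U))$ is reductive, possibly disconnected.
\item If $H_\sigma=H$, then $\sigma$ extends to $\pi_1(U)$ and is the parameter of a cuspidal representation of $G(\AAA)$ with non-zero $K$-fixed vectors.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ be minimal among the standard parabolic subgroups, $G$ included, for which the constant term $\varphi_P$ is non-zero. Let $M$ be its standard Levi subgroup. By the Iwasawa and Bruhat decompositions, there is a family $w=(w_x)_{x\in S}$ of representatives of Weyl group elements such that the function
\[\psi(m)=\delta_P(m)^{-1/2}\varphi_P(mw)\]
on $M(F)\backslash M(\AAA)$ is non-zero. It is cuspidal by the minimality of $P$. It is right invariant under $M(\ooo_x)$ for $x\notin S$, and under an Iwahori subgroup of $M(F_x)$ for $x\in S$. Let $\HH_M$ be the analogue of $\HH$ for $M$. Restriction of class functions from $H$ to $\hat M$ defines a map $\HH\to\HH_M$, through which $\HH$ acts on $\psi$ by the character $a$.

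Fix $x_0\in|U|$ and let $\Xi=\{\lambda(\varpi_{x_0})\mid\lambda\in X_*(Z_M)\}$. This is a cocompact lattice in $Z_M(F)\backslash Z_M(\AAA)$. The algebra $\HH_{M,x_0}$ contains the translations by $\Xi$ and is finite over $\HH_{x_0}$. Hence $\HH_{M,x_0}\psi$ is finite dimensional. After replacing $\psi$ by another vector of this space, we may assume that $\Xi$ acts on $\psi$ by a character.

An element $z$ of the connected centre $X^*(M)\otimes\mathbb{C}^\times$ of $\hat M$ defines, through the degree map, an unramified character $\eta_z$ of $M(F)\backslash M(\AAA)$. The map $z\mapsto\eta_z|_\Xi$ is an isogeny of tori. So we can choose $z$ such that $\eta_z^{-1}\psi$ is $\Xi$-invariant. Choose $\tau$ such that this function has a non-zero component in $\mathfrak H_\tau$, and put
\[\sigma=\tau\cdot z^{\deg}:W(U)\longrightarrow\hat M(\Ql)\subseteq H(\Ql).\]
The algebra $\HH_M$ acts on $\eta_z\mathfrak H_\tau$ through the classes of the $\sigma(\Frob_x)$. This proves (1).

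The component in $\mathfrak H_\tau$ is still Iwahori-invariant at $S$. Thus some cuspidal representation occurring in $\mathfrak H_\tau$ has Iwahori-fixed vectors at every $x\in S$. Its components at these places are subquotients of unramified principal series \cite{Borel}. By (L2), the semisimplified restriction of $\tau$ at $x$ is unramified, so inertia acts unipotently. Wild inertia has finite image, and therefore acts trivially. This proves (2).

The group $H_\sigma$ is normal in the Zariski closure of the image of $\tau$, which is reductive. This gives (3). Finally, $H_\sigma=H$ forces $M=G$ and $z=1$, which gives (4).
\end{proof}

\subsection{Sums of Frobenius traces}
An irreducible lisse sheaf on $U$ with determinant of finite order is pure of weight $0$ \cite[Théorème VII.6]{LL}. Every irreducible lisse Weil sheaf is a twist of such a sheaf \cite[1.3.4, 1.3.14]{Weil2}, and so is pure of some real weight.

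\begin{lemm}\label{weil}
Let $\mathcal F$ be a tame lisse Weil sheaf of rank $d$ on $U$ whose irreducible constituents have weights in $[-1/4,1/4]$. Let $\beta_1,\dots,\beta_m$ be the eigenvalues of Frobenius on the coinvariants of $\mathcal F$ under $\pi_1(\overline U)$. Then $|\beta_i|\geq q^{-1/8}$, and for all $n\geq1$,
\[\Big|\,n\sum_{x\in U_n}\Tr(\Frob_x\mid\mathcal F)-q^n\sum_{i=1}^m\beta_i^n\Big|\leq 8db\,q^{5n/8}.\]
\end{lemm}

\begin{proof}
The coinvariants define a geometrically constant quotient of $\mathcal F$, which gives the bound on $|\beta_i|$. Now apply the Grothendieck--Lefschetz formula over $\mathbb{F}_{q^n}$. The group $H^2_c$ contributes $q^n\sum\beta_i^n$. Since $\mathcal F$ is tame, its Euler characteristic is $d(2-b)$. Hence $\dim H^0_c\leq d$ and $\dim H^1_c\leq db$. The eigenvalues on these two groups have absolute value at most $q^{5/8}$ by \cite[3.3.1, 3.3.10]{Weil2}. Finally, the number of points of $U(\mathbb{F}_{q^n})$ of degree less than $n$ is at most
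\[\sum_{1\leq j\leq n/2}(2+2g)q^j\leq 6b\,q^{n/2},\]
and each contributes at most $d\,q^{n/8}$.
\end{proof}

For the constant sheaf, the lemma gives
\begin{equation}\label{PNT}
\tfrac12q^n\leq n\,|U_n|\leq 2q^n\qquad\text{whenever } q^{n/4}\geq16b.
\end{equation}

\subsection{A criterion for Zariski density}
We need two standard facts, whose proofs we recall.

\begin{lemm}\label{test}
There is a self-dual representation $V$ of the adjoint group of $H$ such that $V^H=0$, and $V^{H'}\neq0$ for every proper closed reductive subgroup $H'\subset H$, connected or not.
\end{lemm}

\begin{proof}
Let $H_i$ be the simple factors of the adjoint group. By Jordan's theorem there is an integer $J$ such that every finite subgroup of an $H_i$ has an abelian subgroup of index at most $J$. The irreducible representations of such a finite group have dimension at most $J$. Choose an irreducible representation $E_i$ of $H_i$ of dimension greater than $J$. Put
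\[E=\mathrm{Lie}(H)\oplus\bigoplus_iE_i,\qquad \End(E)=\End(E)^H\oplus V,\]
where $V$ is the $H$-stable complement.

We claim that $E$ has a subspace which is stable under $H'$ but not under $H$. If $\mathrm{Lie}(H')$ is not an ideal, it is such a subspace. Otherwise it is a proper ideal. Then $H'$ has finite image in some $H_i$, and $E_i$ is reducible under $H'$. This proves the claim. An $H'$-equivariant projector onto this subspace is not $H$-invariant, so $V^{H'}\neq0$.
\end{proof}

The next lemma is an elementary case of Turán's power sum inequalities.

\begin{lemm}\label{power}
Let $z_1,\dots,z_m\in\mathbb{C}$ and $\rho=\max|z_i|>0$. Then $|\sum_iz_i^j|\geq\rho^j/m$ for some $j$ with $1\leq j\leq m$.
\end{lemm}

\begin{proof}
Assume $\rho=1$, and suppose that the first $m$ power sums are bounded in absolute value by some $\theta<1/m$. By Newton's identities and induction, so are the elementary symmetric functions of degrees $1,\dots,m$. Evaluating $\prod_i(z-z_i)$ at a root of absolute value $1$ gives $1\leq m\theta$, a contradiction.
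\end{proof}

We fix $V$ as in Lemma \ref{test} and put $d=\dim V$. For $h\in H(\mathbb{C})$ and $a\in\CC$, let
\[\chi_j(h)=\Tr(h^j\mid V),\qquad A_n(a)=n\sum_{x\in U_n}\chi_1(a_x).\]
Let $k$ be a positive integer such that
\begin{equation}\label{klarge}
q^{k/4}\geq16d^2b.
\end{equation}
By \eqref{PNT} we can fix a point $x_1\in U_k$. Let $\Omega_k\subseteq\CC$ be the open set defined by
\begin{equation}\label{Omega}
|\chi_j(a_{x_1})|<\frac{q^{k/8}}{d}\quad\text{and}\quad|A_{jk}(a)|<\frac{q^{7jk/8}}{2d},\qquad 1\leq j\leq d.
\end{equation}

\begin{theorem}\label{criterion}
Let $a$ and $\sigma$ be as in Proposition \ref{param}. If $a\in\Omega_k$, then $H_\sigma=H$.
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the Weil sheaf defined by $\sigma$ and $V$. Suppose that it has a constituent of weight outside $[-1/4,1/4]$. Since $V$ is self-dual, $a_{x_1}$ has an eigenvalue on $V$ of absolute value greater than $q^{k/8}$. By Lemma \ref{power}, this contradicts the first inequality in \eqref{Omega}. Hence Lemma \ref{weil} applies to $\mathcal F$.

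Suppose that $H_\sigma\neq H$. This group is reductive, so by Lemma \ref{test} its coinvariants in $V$ have dimension $m$ with $1\leq m\leq d$. Apply Lemma \ref{power} to the numbers $\beta_i^k$. We find $n=jk$, with $1\leq j\leq d$, such that $|\sum\beta_i^n|\geq q^{-n/8}/d$. By Lemma \ref{weil} and \eqref{klarge},
\[|A_n(a)|\geq\frac{q^{7n/8}}d-8db\,q^{5n/8}\geq\frac{q^{7n/8}}{2d}.\]
This contradicts the second inequality in \eqref{Omega}.
\end{proof}

\section{The pre-trace formula}\label{S3}

The aim of this section is to reduce Theorem \ref{MAIN} to the existence of one point of $Y$ with large injectivity radius.

\subsection{Heights and Plancherel measures}
For $h\in G(F_x)$, let $|h|_x$ be the least integer $i\geq0$ such that $\Ad(h)\mathfrak g(\ooo_x)\subseteq\varpi_x^{-i}\mathfrak g(\ooo_x)$. On the double coset $G(\ooo_x)\lambda(\varpi_x)G(\ooo_x)$ it equals the maximum of $\langle\alpha,\lambda\rangle$ over all roots $\alpha$. In particular $|h|_x=0$ if and only if $h\in G(\ooo_x)$. Define the height of $h\in G(\AAA)$ by
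\[\hgt(h)=\sum_x|h_x|_x\deg x.\]
We have $\hgt(h^{-1})=\hgt(h)$ and $\hgt(hh')\leq\hgt(h)+\hgt(h')$.

We say that $f\in\HH$, or $\hat f$, has height at most $r$ if $\hgt\leq r$ on the support of $f$. The Satake transform is triangular for the dominance order \cite{Gross}. So there is an integer $C\geq1$, depending only on $H$, such that
\begin{equation}\label{supp}
a\longmapsto\chi_j(a_x)\ \text{ has height at most } C\deg x\qquad(1\leq j\leq d,\ x\in|U|).
\end{equation}

Let $\nu_x$ be the spherical Plancherel measure of $G(F_x)$ \cite{Macdonald}. It is a probability measure carried by the classes that meet a maximal compact subgroup of $H(\mathbb{C})$. In particular $|\chi_j|\leq d$ on its support. The product $\nu=\prod_{x\in|U|}\nu_x$ satisfies
\begin{equation}\label{planch}
\int_\CC|\hat f|^2\,d\nu=(f^**f)(1),\qquad\text{where } f^*(h)=\overline{f(h^{-1})}.
\end{equation}

By the Kato--Lusztig formula \cite{Kato,Lusztig}, the $\nu_x$-integral of an irreducible character of $H$ is the value at $q_x^{-1}$ of the $q$-analogue of its zero weight multiplicity. This polynomial has non-negative coefficients, whose sum is that multiplicity. Its constant term vanishes unless the character is trivial. Since $V^H=0$, we get
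\begin{equation}\label{mean}
\Big|\int\chi_1\,d\nu_x\Big|\leq\frac d{q_x}.
\end{equation}

\begin{lemm}\label{variance}
Let $n\geq k$, and let $(u_x)_{x\in U_n}$ be complex numbers. Then
\[\int_\CC\Big|\sum_{x\in U_n}u_x\chi_1(a_x)\Big|^2d\nu(a)\leq2d^2\sum_{x\in U_n}|u_x|^2.\]
\end{lemm}

\begin{proof}
The summands are independent, so the variance is at most $d^2\sum|u_x|^2$. By \eqref{mean} and the Cauchy--Schwarz inequality, the squared absolute value of the mean is at most $|U_n|\,d^2q^{-2n}\sum|u_x|^2$. Finally $|U_n|\leq q^{2n}$ by \eqref{PNT}.
\end{proof}

\subsection{The spectral measure of a free point}

\begin{definition}
Let $r\geq0$. An element $y\in G(\AAA)$ is $r$-free if $\gamma=1$ is the only element of $G(F)$ such that
\[\hgt(y^{-1}\gamma y)\leq r\quad\text{and}\quad y_x^{-1}\gamma y_x\in K_x\ \text{ for all }x\in S.\]
\end{definition}

In Weil's dictionary, $y$ is a $G$-bundle with flags at $S$. The condition says that it has no non-trivial meromorphic automorphism which is regular at $S$, preserves the flags, and has polar degree at most $r$.

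Let $y$ be $r$-free. Then $G(F)\cap yKy^{-1}=1$, so the characteristic function $\varphi_y$ of its class is a unit vector of $L^2(Y)$. The operators $T_f$ on $L^2(Y)$ are bounded, commute with each other, and satisfy $T_f^*=T_{f^*}$. The spectrum of the $C^*$-algebra that they generate is a compact subset of $\CC$. Let $\mu_y$ be the spectral measure of $\varphi_y$. It is the probability measure on this spectrum such that
\[\int\hat f\,d\mu_y=\langle T_f\varphi_y,\varphi_y\rangle=(T_f\varphi_y)(y).\]

\begin{prop}\label{spectral}
Let $y$ be $r$-free.
\begin{enumerate}
\item If $f\in\HH$ has height at most $r/2$, then $\int|\hat f|^2d\mu_y=\int|\hat f|^2d\nu$.
\item For $\mu_y$-almost every $a$, the hypothesis of Proposition \ref{param} is satisfied.
\end{enumerate}
\end{prop}

\begin{proof}
Unfolding gives the pre-trace formula
\[\int|\hat f|^2\,d\mu_y=(T_{f^**f}\,\varphi_y)(y)=\sum_{\gamma\in G(F)}(f^**f)(y^{-1}\gamma y).\]
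The function $f^**f$ has height at most $r$, so only $\gamma=1$ contributes. Now (1) follows from \eqref{planch}.

For $z\in Y$, evaluation at $z$ is a bounded linear form on $L^2(Y)$. By the spectral theorem there is $\Phi_z\in L^2(\mu_y)$ such that
\[(T_f\varphi_y)(z)=\int\hat f\,\Phi_z\,d\mu_y\qquad\text{for all }f\in\HH,\]
and $\Phi_y=1$. Given $f$ and $z$, there is a finite family of numbers $t_{z'}$ such that $(T_f\varphi)(z)=\sum t_{z'}\varphi(z')$ for every function $\varphi$ on $Y$. Apply this to $\varphi=T_{f'}\varphi_y$ for all $f'\in\HH$. The functions $\hat{f'}$ are dense in $L^2(\mu_y)$, so
\[\sum_{z'}t_{z'}\Phi_{z'}=\hat f\,\Phi_z\quad\text{almost everywhere.}\]
The set $Y$ is countable and $\HH$ has a countable basis. Hence, for almost every $a$, the function $z\mapsto\Phi_z(a)$ is a non-zero eigenfunction with eigenvalue $a$.
\end{proof}

\subsection{A lower bound for the number of Zariski dense parameters}

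\begin{theorem}\label{count}
There is an integer $k_0$, depending only on $H$, with the following property. Suppose that $k\geq k_0$ satisfies \eqref{klarge}, and that $G(\AAA)$ has a $2Cdk$-free element $y$. Then there are at least $q^k/(8d^2k)$ homomorphisms $\sigma$ as in Proposition \ref{param} with $H_\sigma=H$, for which the functions $x\mapsto\chi_1(\sigma(\Frob_x))$ on $U_k$ are pairwise distinct.
\end{theorem}

\begin{proof}
By \eqref{supp}, all the functions in \eqref{Omega} have height at most $Cdk$. So Proposition \ref{spectral}(1) applies to them. With Lemma \ref{variance} and \eqref{PNT}, we obtain for $1\leq j\leq d$ and $n=jk$,
\[\int|\chi_j(a_{x_1})|^2\,d\mu_y\leq d^2,\qquad\int|A_n|^2\,d\mu_y\leq4d^2n\,q^n.\]
Chebyshev's inequality gives
\[\mu_y(\CC-\Omega_k)\leq d^5q^{-k/4}+\sum_{j=1}^d16d^4jk\,q^{-3jk/4}.\]
Choose $k_0$ so that the right-hand side is at most $1/2$ for all $k\geq k_0$ and $q\geq2$. By Proposition \ref{spectral}(2) and Theorem \ref{criterion}, there is a set of measure at least $1/2$ all of whose points come from homomorphisms $\sigma$ with $H_\sigma=H$.

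Fix one such $\sigma$. Put $v_x=\chi_1(\sigma(\Frob_x))$ and $\Sigma=\sum_{x\in U_k}|v_x|^2$. Every irreducible representation of $H$ defines, through $\sigma$, an irreducible sheaf with trivial determinant. Such a sheaf is pure of weight $0$. So the sheaf defined by $V\otimes V^\vee$ is pure of weight $0$, and its trace at $x$ is $|v_x|^2$. Its geometric coinvariants are the $H$-coinvariants. They are non-zero, and Frobenius acts trivially on them. By Lemma \ref{weil} and \eqref{klarge},
\[k\Sigma\geq q^k-8d^2b\,q^{5k/8}\geq q^k/2.\]

Let $Z$ be the set of $a\in\CC$ such that $\chi_1(a_x)=v_x$ for all $x\in U_k$. The function $\sum_{x\in U_k}\overline{v_x}\chi_1(a_x)$ has height at most $Ck$ and equals $\Sigma$ on $Z$. By Proposition \ref{spectral}(1) and Lemma \ref{variance},
\[\mu_y(Z)\leq\frac{2d^2}{\Sigma}\leq\frac{4d^2k}{q^k}.\]
At least $q^k/(8d^2k)$ distinct sets $Z$ are thus needed to cover a set of measure $1/2$.
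\end{proof}

\section{Bundles without meromorphic automorphisms}\label{S4}

We now construct $r$-free elements with $r$ proportional to $b$. There are two constructions, according as the genus or the number of punctures dominates.

\subsection{Preliminaries}
Since $G$ is adjoint, the simple roots form a basis of $X^*(T)$. Let $\rho^\vee$ be the cocharacter which takes the value $1$ on each of them. We use two facts, valid in every characteristic.
\begin{enumerate}
\item[(G1)] Every root $\alpha$ is conjugate to a simple root, and hence is a primitive vector of $X^*(T)$. In particular $d\alpha\neq0$ on $\mathfrak t$.
\item[(G2)] The adjoint representation is a closed immersion. Hence $B$, which is the parabolic subgroup attached to $\rho^\vee$, is the stabilizer in $G$ of the decreasing filtration of $\mathfrak g$ by the weights of $\rho^\vee$.
\end{enumerate}
We write $\Ad(\gamma)$ as a matrix in an $\Fq$-basis of $\mathfrak g$ consisting of root vectors and a basis of $\mathfrak t$.

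Let $\Delta(r)$ be the number of effective divisors on $X$ of degree at most $r$. Evaluating the zeta function $Z_X(t)=\sum_{D\geq0}t^{\deg D}$ at $t=q^{-6}$ gives
\begin{equation}\label{div}
\Delta(r)\leq q^{6r}\frac{(1+q^{-11/2})^{2g}}{(1-q^{-6})(1-q^{-5})}\leq2q^{g/8+6r}.
\end{equation}
For $g$ larger than an absolute constant, \eqref{PNT} applied to $X$ gives at least $q^{2g}/(4g)$ closed points of degree $2g$. A divisor class of degree $2g$ contains at most $q^{g+1}$ effective divisors. For such $g$ we therefore have
\begin{equation}\label{class}
|\Pic^0_X(\Fq)|\geq\frac{q^{g-1}}{4g}.
\end{equation}

\subsection{Curves of large genus}
We first choose a $T$-bundle whose automorphisms of small height all lie in $T$. A modification at one point then removes these automorphisms.

\begin{lemm}\label{torus}
Suppose that $g$ is large in terms of $e$, and let $R\geq0$ be an integer with $24e(R+1)\leq g$. There is $t\in T(\AAA)$ such that every $\gamma\in G(F)$ with $\hgt(t^{-1}\gamma t)\leq R$ lies in $T(F)$.
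\end{lemm}

\begin{proof}
For $t\in T(\AAA)$ and $\mu\in X^*(T)$, let $L_\mu$ be the divisor $-\mathrm{div}(\mu(t))$. The divisors $L_\alpha$, for $\alpha$ simple, can be prescribed freely. Choose their classes independently and uniformly among the classes of degree $R+1$. By (G1), for every root $\alpha$ the class of $L_\alpha$ is uniformly distributed among the classes of its degree.

Call a class small if it contains a difference $D'-D$ of effective divisors of degrees at most $e(R+1)$. By \eqref{div}, the number of small classes is at most
\[\Delta(e(R+1))^2\leq4q^{3g/4}.\]
By \eqref{class}, the probability that $L_\alpha$ is small for some positive root $\alpha$ is at most $16eg\,q^{1-g/4}$. This is less than $1$ for large $g$. Fix $t$ for which none of these classes is small.

Suppose that $\hgt(t^{-1}\gamma t)\leq R$. There is an effective divisor $D$ of degree at most $R$ which bounds the poles of all entries of $\Ad(t^{-1}\gamma t)$. So an entry of $\Ad(\gamma)$, in a row of weight $\mu$ and a column of weight $\mu'$, belongs to
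\[H^0(X,\ooo_X(L_\mu-L_{\mu'}+D)).\]
This divisor has degree at most $(R+1)\langle\mu-\mu',\rho^\vee\rangle+R$. The degree is negative if $\langle\mu,\rho^\vee\rangle<\langle\mu',\rho^\vee\rangle$. Hence $\gamma\in B(F)$ by (G2).

Next take $\mu=\alpha$ a positive root and $\mu'=0$. A non-zero entry would make $L_\alpha+D$ equivalent to an effective divisor of degree at most $e(R+1)$, and $L_\alpha$ would be small. So these entries vanish, and $\Ad(\gamma)$ preserves $\mathfrak t\otimes F$.

Write $\gamma=\gamma_0v$ with $\gamma_0\in T(F)$ and $v\in N(F)$, and write $v$ as a product of elements of root groups. Suppose that $v\neq1$. Among the roots with non-zero coordinate in $v$, choose $\alpha$ with $\langle\alpha,\rho^\vee\rangle$ minimal, and let $v_\alpha$ be its coordinate. For $\xi\in\mathfrak t$, the $\alpha$-component of $\Ad(v)\xi$ is $-v_\alpha\,d\alpha(\xi)$. By (G1) it is non-zero for some $\xi$, a contradiction. Thus $\gamma\in T(F)$.
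\end{proof}

\begin{prop}\label{genus}
There are $\varepsilon_1>0$ and $g_1$, depending only on $H$, such that for $g\geq g_1$ and any $S$ there is a $\lfloor\varepsilon_1g\rfloor$-free element.
\end{prop}

\begin{proof}
Put $r=\lfloor\varepsilon_1g\rfloor$ and $R=r+4e(r+1)$. If $\varepsilon_1$ is small and $g$ is large, Lemma \ref{torus} applies to $R$ and gives an element $t$. Increasing $g_1$ if necessary, \eqref{PNT} applied to $X$ gives a closed point $x$ of degree $r+1$.

Let $u_\alpha:\mathbb{G}_a\to N$ be the root homomorphisms, and put
\[u=\prod_{\alpha\text{ simple}}u_\alpha(\varpi_x^{-1})\in N(F_x),\qquad y=tu.\]
The element $u$ is conjugate by $\rho^\vee(\varpi_x)$ to an element of $N(\Fq)$. So $|u|_x\leq2e$, and $\hgt(u)\leq2e(r+1)$.

Suppose that $\hgt(y^{-1}\gamma y)\leq r$. Then $\hgt(t^{-1}\gamma t)\leq R$. Hence $\gamma\in T(F)$, and $y^{-1}\gamma y=u^{-1}\gamma u$. Since $\deg x>r$, this element is integral at $x$:
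\[\gamma\cdot(\gamma^{-1}u^{-1}\gamma)u\in B(F_x)\cap G(\ooo_x)=T(\ooo_x)N(\ooo_x).\]
For a simple root $\alpha$, the $\alpha$-coordinate is a homomorphism $N\to\mathbb{G}_a$. Its value on $(\gamma^{-1}u^{-1}\gamma)u$ is $\varpi_x^{-1}(1-\alpha(\gamma)^{-1})$. So the rational function $\alpha(\gamma)-1$ vanishes at $x$.

At any other place $z$, this function has a pole of order at most $|\gamma|_z=|y_z^{-1}\gamma y_z|_z$. Its polar divisor therefore has degree at most $r$, while it has a zero of degree $r+1$. It follows that $\alpha(\gamma)=1$ for all simple $\alpha$. Since $G$ is adjoint, $\gamma=1$.
\end{proof}

\subsection{Curves with many punctures}
Here we take the trivial bundle and choose the flags at random.

\begin{lemm}\label{flags}
There is $\delta\in(0,1]$, depending only on the root system, with the following property. For every finite field $\mathbb{F}_Q$ and every $\gamma\neq1$ in $G(\mathbb{F}_Q)$, the proportion of $h\in G(\mathbb{F}_Q)$ such that $h^{-1}\gamma h\in B$ is at most $Q^{-\delta}$.
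\end{lemm}

\begin{proof}
Let $B^-=TN^-$ be the opposite Borel subgroup. If all conjugates of $\gamma$ under $G(\mathbb{F}_Q)$ lie in $B$, then they all lie in $B\cap B^-=T$. Conjugating by $u_\alpha(1)$ gives $\alpha(\gamma)=1$ for every simple $\alpha$, so $\gamma=1$. The proportion is therefore always less than $1$. It remains to show that it is $O(1/Q)$, uniformly in $\gamma$.

The condition on $h$ is closed, depends only on $hB$, and does not hold identically. So it does not hold identically on the open cell $N^-B/B$. By (G2), on this cell it is the vanishing of certain entries of $\Ad(h^{-1}\gamma h)$. These are polynomials in the coordinates of $h\in N^-$, of degree bounded in terms of the root system. A non-zero polynomial of bounded degree vanishes on a proportion $O(1/Q)$ of an affine space. The complement of the open cell also contains a proportion $O(1/Q)$ of the rational points of $G/B$.
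\end{proof}

\begin{prop}\label{punct}
There are $\varepsilon_2>0$ and $s_1$, depending only on $H$, such that for $s\geq s_1$ and $g\leq\delta s$ there is a $\lfloor\varepsilon_2s\rfloor$-free element.
\end{prop}

\begin{proof}
Put $r=\lfloor\varepsilon_2s\rfloor$. Let $\Gamma$ be the set of $\gamma\neq1$ in $G(F)$ which are integral at $S$ and satisfy $\hgt(\gamma)\leq r$. For $\gamma\in\Gamma$, all entries of $\Ad(\gamma)$ lie in $H^0(X,\ooo_X(D))$ for some effective $D$ of degree at most $r$. This space has dimension at most $r+1$. By \eqref{div},
\[|\Gamma|\leq2q^{g/8+6r+e^2(r+1)}.\]
Some entry of $\Ad(\gamma)-1$ is non-zero, and its divisor of zeros has degree at most $r$. So the points of $S$ at which $\gamma$ reduces to $1$ have total degree at most $r$.

Choose $y_x\in G(\ooo_x)$ independently and uniformly for $x\in S$, and put $y_x=1$ elsewhere. Then $y$ is $r$-free unless some $\gamma\in\Gamma$ satisfies $y_x^{-1}\gamma y_x\in K_x$ for all $x\in S$. By Lemma \ref{flags}, the probability of this event is at most
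\[|\Gamma|\,q^{-\delta(s-r)}\leq q^{1+e^2+(7+e^2)r-7\delta s/8}.\]
This is less than $1$ if $\varepsilon_2=\delta/(14+2e^2)$ and $s$ is large.
\end{proof}

\section{Conclusion of the proofs}\label{S5}

\subsection{Proof of Theorem \ref{MAIN}}
Suppose first that $H$ is simply connected. If $g>\delta s$, then $b\leq(2+1/\delta)g$, and we use Proposition \ref{genus}. If $g\leq\delta s$, then $b\leq3s$, and we use Proposition \ref{punct}. In both cases, for large $b$, there is a $\lfloor\varepsilon b\rfloor$-free element, where $\varepsilon>0$ depends only on $H$. Put
\[k=\Big\lfloor\frac{\varepsilon b}{2Cd}\Big\rfloor.\]
Since $q\geq2$ and $k$ grows linearly with $b$, there is $b_0$ depending only on $H$ such that, for $b\geq b_0$,
\[k\geq k_0,\qquad q^{k/4}\geq16d^2b,\qquad \frac{q^k}{8d^2k}\geq q^{cb}\quad\text{with } c=\frac{\varepsilon}{4Cd}.\]
Theorem \ref{count} now gives at least $q^{cb}$ homomorphisms $\sigma$ with $H_\sigma=H$. By Proposition \ref{param}, they extend to $\pi_1(U)$ and have unipotent local monodromies.

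For general $H$, apply this to the simply connected cover, and compose with the isogeny to $H$. Zariski density and unipotence are preserved. The representation $V$ factors through the adjoint group, and the Frobenius traces on $V$ distinguish our homomorphisms. They are therefore pairwise non-conjugate in $H$. \qed

\subsection{Proof of Theorem \ref{CUSP}}
Take $S=\emptyset$. By Proposition \ref{param}(4), each $\sigma$ constructed above is the parameter of an everywhere unramified cuspidal representation of $G(\AAA)$. These representations are pairwise non-isomorphic, since their Satake parameters differ at some point of degree $k$. We saw in the proof of Theorem \ref{count} that $\sigma$ is pure of weight $0$ in every representation of $H$. So all the Satake parameters meet a maximal compact subgroup of $H(\mathbb{C})$, and all the local components are tempered. \qed

\subsection{Proof of Corollary \ref{COVER}}
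We use the following result of \cite[\S6]{BHKT}, which rests on work of L.~Lafforgue, Chin and Larsen. Let $H$ be split, semisimple and simply connected, and let $\sigma:\pi_1(X)\to H(\Ql)$ have Zariski dense image. Then $\sigma$ belongs to a compatible system $(\sigma_\lambda)$ of $H$-valued representations of $\pi_1(X)$. Moreover there is a number field $E$ such that, for all primes $\ell'$ split in $E$ outside a set of Dirichlet density zero, and for $\lambda\mid\ell'$, the image of $\sigma_\lambda$ is isomorphic to $H(\mathbb{Z}_{\ell'})$.

Apply this to a homomorphism given by Theorem \ref{MAIN}. For a set of primes $\ell'\geq5$ of positive density we obtain a surjection $\pi_1(X)\to H(\mathbb{F}_{\ell'})$. The image of the geometric fundamental group is a normal subgroup with cyclic quotient. Since $H(\mathbb{F}_{\ell'})$ is perfect, this image is the whole group. The corresponding étale cover is therefore geometrically connected. \qed

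\end{document}
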